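# A Deterministic O(log D)-Competitive Algorithm for Online Multi-Level Aggregation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For online multi-level aggregation on a tree with depth $D$ and $n$ nodes, the best known competitive ratios are $O(D)$ and $O(\log n)$, even in the special case of deadlines. We improve both exponentially. We give a deterministic algorithm with ratio $O(\min\{\log D,\log\log n\})$ for arbitrary delay functions. The algorithm dominates, node by node, a forecast derived from offline optima. The forecast uses a prior on inputs, and Sperner's lemma provides a single prior that works on every input.

## 1. Introduction

### The problem

In the *multi-level aggregation problem* (MLAP) [5], a rooted tree $\mathcal T$ with $n$ nodes and positive node weights $w_v$ is known in advance. Its depth $D$ is the largest number of nodes on a root–leaf path.

Finitely many requests arrive over time. A request has a node, an arrival time $a$, and a delay function $\omega$, all revealed at time $a$. The function $\omega$ takes values in $[0,\infty]$ and is zero up to time $a$. It is nondecreasing and left-continuous, and it tends to infinity. (Section 5 also treats bounded delays.)

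A *service* buys a subtree containing the root, pays its weight, and serves all requests waiting at its nodes. A request served at time $s$ pays $\omega(s)$. The goal is to minimize the total cost. A *deadline* is the special case in which $\omega$ jumps from $0$ to $\infty$. Depths one and two give the TCP acknowledgment and joint replenishment problems.

### Previous results

Partition $\mathcal T$ into downward paths ending at leaves, so as to minimize the largest number of parts met by a root–leaf path. This minimum is the *caterpillar dimension* $H$. The heavy-path decomposition gives $H\le\min\{D,1+\log_2 n\}$.

| Source | Deadlines | General delays |
|---|---|---|
| Bienkowski et al., 2016 [5] | $D^2 2^D$ | $O(D^4 2^D)$ |
| Buchbinder, Feldman, Naor, Talmon, 2017 [6] | $O(D)$ | |
| Azar, Touitou, 2019 [3] | | $O(D^2)$ |
| Azar, Touitou, 2020 [4] | $O(\log n)$ | $O(\log n)$ |
| McMahan, 2021 [11] | $D$ | |
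| Lin, Turoczy, 2026 [10] | $O(H)$ | |
| Ahmadian, Chawla, Kumar, Purohit, Zhang, 2026 [1] | $D$ | $2D$ |

The best known lower bound is $4$ [5]. To our knowledge, it was open whether any algorithm achieves ratio $o(D)$ on all trees, even with randomization and only deadlines.

### The new result

**Theorem 1.** On every weighted tree, MLAP with general delays has a deterministic online algorithm with competitive ratio $O(\log(1+H))$ and no additive term. In particular, the ratio is $O(\log D)$ and $O(\log\log n)$.

So linear dependence on the depth is not necessary. The theorem concerns the competitive ratio only: the algorithm uses a finite but enormous preprocessing step, and we do not optimize constants. We do not settle whether a constant ratio is possible.

### Method and credit

Our algorithm resembles that of Albers and Quedenfeld [2] for heterogeneous data centers. Theirs repeatedly computes an offline optimum and dominates it in every coordinate, without giving up what it has bought when that optimum changes. Its analysis treats each coordinate separately and cuts time into disjoint intervals paid for by the optimum.

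In our algorithm, tree nodes are the coordinates. The quantity to dominate at a node is the time of the optimum's next visit, because requests due before then should be served in advance. Three ingredients are needed.

1. **Forecasts.** The next visit depends on future arrivals. We therefore use the optima of all continuations of the input prefix, weighted by a prior. Kesselheim, Molinaro, Patton and Singla [9] use such posteriors, together with minimax, for other online problems.
2. **Ranks.** A node uses a quantile of its forecast that depends on the largest power of two dividing its depth. As in a Fenwick tree [7], only $O(\log D)$ ancestors then matter to any node.
3. **One prior for all inputs.** Minimax would give only a randomized algorithm. We prove a bound that survives perturbations of the prior and then apply Sperner's lemma. This step is modeled on Levin's construction of a neutral measure; see [8].

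Besides Sperner's lemma, we use two inequalities of Doob for a finite martingale $Y_0,Y_1,\dots$ with values in $[0,1]$:

- $\Pr(\max_s Y_s\ge\alpha)\le \mathbb E[Y_0]/\alpha$.
- The expected number of upcrossings of $[\alpha,\beta]$ is at most $\alpha/(\beta-\alpha)$.

## 2. A finite problem and the algorithm

Until Section 5, time is $1,\dots,T$. A *ticket* $r$ has a node $v_r$, an arrival time $a_r$, a due time $y_r\in[a_r,T]$, and a penalty $c_r\in(0,\infty]$. These are revealed on arrival. A schedule *misses* $r$, and pays $c_r$, if no service during $[a_r,y_r]$ contains $v_r$. An input is a nonempty finite list of tickets in order of arrival. Its optimal cost is positive and finite.

Put
$$k=\lfloor\log_2D\rfloor+2,\qquad C=384\cdot137\,k .$$

**Proposition 2.** For every finite family $\mathcal I$ of ticket inputs, some deterministic online algorithm costs at most $2C\cdot\mathrm{OPT}(I)$ on every $I\in\mathcal I$. It makes services only at due times of tickets that have arrived.

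### Forecasts

Fix an optimal schedule for each $I\in\mathcal I$. A node is *visited* at time $t$ if this schedule includes it in a service at $t$. By convention, every node is also visited at time $T+1$, at no cost. A visit to a node is also a visit to all its ancestors. We reserve the word *buy* for the online algorithm.

A *prior* $\pi$ is a distribution on $\mathcal I$ with full support. Write $P_t$ for probability under $\pi$, conditioned on the tickets that have arrived by time $t$. Set
$$\delta=\frac1{32k},\qquad \kappa=\frac{\delta}{4(T+1)},\qquad \eta=\frac\kappa2 .$$
For $1\le t\le T$ and $t\le y\le T+1$, define
$$p_u(t,y)=P_t\big(u\text{ is visited in }(t,y]\big)+\kappa y .$$
If $z$ is an ancestor of $u$, then $p_z\ge p_u$. The term $\kappa y$ breaks ties:
$$p_u(t,y)\le p_u(t,y')-2\eta\qquad\text{for } y<y'. \tag{1}$$

The root has depth $1$. Let $\operatorname{rank}(u)$ be the largest $i$ such that $2^i$ divides the depth of $u$. Define
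$$q_u=(k+\operatorname{rank}(u))\,\delta\in\left[\tfrac1{32},\ \tfrac1{16}-2\delta\right].$$
Every downward path has a unique node of maximum rank, since between two odd multiples of $2^i$ lies a multiple of $2^{i+1}$.

### Algorithm $A(\hat\pi)$

The algorithm is given a prior $\hat\pi$. Hats denote quantities computed from it. A ticket is *live* if it has arrived and has been neither served nor dropped. Let $\mathcal T_z$ be the subtree rooted at $z$.

At each time $t$, after the arrivals, do the following.

1. **Drop** each live ticket $r$ with $\hat P_t(\text{the optimum misses }r)>1/16$.
2. Each node $z$ **marks** every live ticket $r$ in $\mathcal T_z$ with $\hat p_z(t,y_r)\le q_z$. Marks are permanent, and a ticket may carry marks of several nodes.
3. If a live ticket is due at $t$, **buy** the smallest subtree $X$ containing the root with this property: whenever a node of $X$ has marked a live ticket $r$, we have $v_r\in X$.

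The root marks every live ticket due at $t$, because $\hat p_{\rm root}(t,t)\le\delta/4$. Hence only dropped tickets can be missed.

Call two priors *close* if, for every time, input and event, their conditional probabilities differ by at most $\eta$. The main estimate is the following.

**Proposition 3.** For every prior $\pi$ there is a function $\Psi_\pi:\mathcal I\to[0,\infty)$ such that:

- $\mathbb E_\pi[\Psi_\pi]\le C\,\mathbb E_\pi[\mathrm{OPT}]$;
- for every $\hat\pi$ close to $\pi$ and every $I\in\mathcal I$, the cost of $A(\hat\pi)$ on $I$ is at most $\Psi_\pi(I)$.

It is essential that $\Psi_\pi$ does not depend on $\hat\pi$.

## 3. Proof of Proposition 3

Fix $\pi$ and a node $v$. Probabilities and expectations refer to $\pi$. "The algorithm" means $A(\hat\pi)$ for an arbitrary $\hat\pi$ close to $\pi$. Let $n_v$ be the number of visits to $v$ during $[1,T]$.

Call a node $u$ on the root-to-$v$ path *visible* if its rank exceeds the ranks of all nodes below it on that path. The node $v$ itself is visible. Ranks of visible nodes increase toward the root, so there are at most $k-1$ visible nodes.

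### 3.1 Why a node is bought again

**Lemma 4.** Suppose the algorithm buys $v$ at time $t'$. Let $t$ be an earlier time at which it bought $v$, or let $t=0$. For each visible $u$, there are a ticket $r$ in $\mathcal T_u$ and a time $\tau\in(t,t']\cap[a_r,y_r]$ such that:

**(a)** $r$ stays live until the service at $t'$, and $u$ has not marked it by time $t$.

**(b)** Either $p_u(\tau,y_r)\le q_u-\delta+\eta$, or $p_{u'}(\tau,y_r)\le q_{u'}+\eta$ for some visible proper ancestor $u'$ of $u$.

**(c)** $p_u(\tau,y_r)\le1/16$, and $P_\tau(u\text{ is visited in }[a_r,\tau])\ge7/8$.

We call $(r,\tau)$ a *witness* for $u$.

*Proof.* If $u$ is the root, take a live ticket due at $t'$ and put $\tau=t'$. Then $p_u(\tau,y_r)\le\delta/4\le q_u-\delta$, which gives (b).

Otherwise, some proper ancestor $z$ of $u$ has marked a ticket $r$ in $\mathcal T_u$ that is live just before the service at $t'$. If not, deleting $\mathcal T_u$ from that service would contradict its minimality. Let $\tau$ be a time at which $z$ marked $r$. If $\tau\le t$, then $r$ would have been served at $t$, because $z$ was bought then. So $\tau>t$.

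By closeness, $p_z(\tau,y_r)\le q_z+\eta$. Let $u'$ be the node of maximum rank on the path from $z$ to $u$. If $u'=u$, then $q_z\le q_u-\delta$, and the first alternative of (b) holds. Otherwise $u'$ is visible, $p_{u'}\le p_z$ and $q_z\le q_{u'}$, so the second alternative holds.

For every $u$, a mark by $u$ at a time at most $t$ would have caused $r$ to be served at $t$. This proves (a).

Part (b) gives $p_u(\tau,y_r)\le 1/16-2\delta+\eta$. Since $r$ was not dropped at $\tau$, the optimum misses it with $P_\tau$-probability at most $1/16+\eta$. If the optimum neither misses $r$ nor visits $u$ in $(\tau,y_r]$, it visits $u$ in $[a_r,\tau]$. This proves (c). ∎

### 3.2 Epochs

Define
$$Q_u(t)=\min\{y\ge t: p_u(t,y)>q_u-\eta\}.$$
Then $t<Q_u(t)\le T+1$.

The first *epoch* of $v$ starts at the first time $t\le T$ with $P_t(v\text{ is visited in }[1,t])\ge1/2$, if there is one.

An epoch starting at $\theta$ has *target* $x=Q_v(\theta)$. Let $\theta'$ be the first $t\in(\theta,x)$ with
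$$P_t(v\text{ is visited in }(\theta,t])\ge1/2,$$
or let $\theta'=x$ if there is no such $t$. The epoch is $[\theta,\theta')$. If $\theta'\le T$, the next epoch starts at $\theta'$.

The epoch boundaries are stopping times and do not depend on $\hat\pi$. By Lemma 4(c) with $t=0$, every purchase of $v$ lies in an epoch.

**Lemma 5.** The expected number of epochs is at most $384\,\mathbb E[n_v]$.

*Proof.* By the choice of $x$,
$$P_\theta(v\text{ is visited in }(\theta,x])\ge q_v-\eta-\delta/4\ge1/64.$$
Therefore
$$P_\theta(v\text{ is visited in }(\theta,\theta'])\ \ge\ \tfrac12P_\theta(\theta'<x)+P_\theta(\theta'=x,\ v\text{ is visited in }(\theta,x])\ \ge\ \tfrac1{128}.$$

The intervals $(\theta,\theta']$ are disjoint. At most $n_v$ of them contain a real visit. One more may contain the visit at $T+1$, but only if a first epoch exists. By the definition of the first epoch, this has probability at most $2\Pr(n_v\ge1)\le 2\,\mathbb E[n_v]$. So the expected number of epochs is at most $128\cdot3\,\mathbb E[n_v]$. ∎

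### 3.3 Purchases within an epoch

**Lemma 6.** For an epoch starting at $\theta$, there is a random variable $N$, not depending on $\hat\pi$, that bounds the number of purchases of $v$ in the epoch. Its conditional expectation at time $\theta$ is at most $137k$.

The idea is to follow a visible node that stands in the way of the next purchase of $v$. There are three ways past it: its forecast falls by about $\delta$, a node of higher rank takes over, or a newly arrived ticket is marked. We show that each happens $O(k)$ times in expectation.

*Proof.* Let $x$ be the target of the epoch. We define an auxiliary process at times $\theta,\dots,x-1$, using only $\pi$ and the observed input. It continues even if the epoch ends earlier.

The process consists of successive *runs*. A run maintains:

- visible nodes $u_1=v,u_2,\dots,u_m$, in upward order;
- their entry times $e_1\le\dots\le e_m$;
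- horizons $x\le B_1\le\dots\le B_m$;
- an event $\mathrm{Bad}$, whose description is determined by the history.

At time $t$, first apply the following rule.

> **Start.** If no run is active and $p_v(t,x)\le1/16$, start a run with $m=1$, $e_1=t$, $B_1=x$ and $\mathrm{Bad}=\{v\text{ is visited in }(t,x)\}$.

If a run is active, repeatedly apply the first applicable rule of the next two, until neither applies.

> **Extend.** If $p_{u_m}(t,B_m)\le q_{u_m}-\delta+\eta$, increase $B_m$ to $Q_{u_m}(t)$.
>
> **Climb.** If a visible proper ancestor $u'$ of $u_m$ has $p_{u'}(t,B_m)\le q_{u'}+\eta$, take the lowest such node. Set $u_{m+1}=u'$, $e_{m+1}=t$ and $B_{m+1}=B_m$. Enlarge $\mathrm{Bad}$ by the event
> $$A_m=\{u_{m+1}\text{ is visited in }(t,B_m]\text{ but }u_m\text{ is not}\},$$
> and increase $m$.

Finally, apply this rule to the active run.

> **Abort.** If $P_t(\mathrm{Bad})>1/4$, end the run.

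A run has at most $k-2$ climbs. We now bound the other operations and then compare the process with the algorithm.

**Step 1: the expected number of runs is at most 2.**
At the start of a run, $\mathrm{Bad}$ has conditional probability at most $1/16$. At a climb, Extend is not applicable, so
$$P_t(A_m)=p_{u_{m+1}}(t,B_m)-p_{u_m}(t,B_m)\le q_{u_{m+1}}-q_{u_m}+\delta .$$
Along any run, these bounds sum to at most $2k\delta=1/16$.

By the union bound and the tower rule, the final event $\mathrm{Bad}$ has probability at most $1/8$, conditioned on the history at the start of the run. At an abort its conditional probability exceeds $1/4$. So a run aborts with conditional probability at most $1/2$. A run that does not abort is the last one.

**Step 2: a run has at most $64k$ extensions in conditional expectation.**
Consider an extension at time $t$ that moves the horizon of a node $u$ from $B$ to $B'$. Associate with it the event that the first visit to $u$ after $t$ lies in $(B,B']$. Its $P_t$-probability is
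$$p_u(t,B')-p_u(t,B)-\kappa(B'-B)\ \ge\ \delta-2\eta-\delta/4\ \ge\ \delta/2 .$$

On any input, at most one of the events associated with a run occurs. To see this, suppose the event above occurs. A later extension takes place at a time $\tilde t<x\le B$. Its node $\tilde u$ is $u$ or an ancestor of $u$, and its old horizon is some $\tilde B\ge B'$. Then $\tilde u$ is visited in $(B,B']\subseteq(\tilde t,\tilde B]$, so the later event does not occur.

Hence the expected number of extensions is at most $2/\delta=64k$.

**Step 3: the definition of $N$.**
Once a run climbs from $u_j$ to $u_{j+1}$, the horizon $B_j$ is fixed. Define
$$U_j=\{u_j\text{ is visited in }[x,B_j]\}.$$
For every node $u_i$ of the run, also define
$$V_i=\{u_i\text{ is visited in }(e_i,x)\}.$$
If $V_{j+1}$ occurs and $A_j$ does not, then $u_j$ is visited in $(e_{j+1},B_j]$. Thus $V_{j+1}\subseteq A_j\cup V_j\cup U_j$. Also $V_1\subseteq\mathrm{Bad}$ and $U_1\subseteq U_2\subseteq\cdots$. By induction,
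$$V_{j+1}\subseteq \mathrm{Bad}\cup U_j\qquad(j<m). \tag{2}$$

Let $Z_j$ count the upcrossings of $[1/4,1/2]$ by the martingale $P_s(U_j)$, for $e_{j+1}\le s\le T$. By Doob's inequality, its conditional expectation at time $e_{j+1}$ is at most $1$. Set
$$N=1+\sum_{\text{runs}}\Big(2+\#\text{extensions}+\#\text{climbs}+\sum_j(2Z_j+1)\Big),$$
where the inner sum has one term per climb. Each run contributes at most $2+64k+4(k-2)\le68k$ in conditional expectation. By Step 1, $N$ has conditional expectation at most $137k$.

**Step 4: an invariant.**
For each node $u_j$ of the current run, there is a time $b_j$, no later than the present, such that
$$p_{u_j}(b_j,y)\le q_{u_j}-\eta\qquad\text{for all }y\in[b_j,B_j). \tag{3}$$
Moreover, $b_1\ge\theta$, and $b_j\ge e_j$ for $j\ge2$.

At a start, take $b_1=\theta$ and use $x=Q_v(\theta)$. After an extension, take the current time and use the definition of $Q$. After a climb, take the current time for the new node and use (1).

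**Step 5: $N$ bounds the purchases.**
Consecutive purchases of $v$ in the epoch, at times $t<t'$, define a *gap* $(t,t']$. Gaps are disjoint. Call a gap *quiet* if no start, extension, climb or abort occurs in it. The number of other gaps is at most the number of these operations, which $N$ counts. It remains to count quiet gaps.

Fix a quiet gap $(t,t']$, and use Lemma 4 to choose a witness for each visible node. We use the following observation.

> Suppose $b\le t$ and $p_u(b,y)\le q_u-\eta$ for all $y\in[b,B)$. Then the witness $(r,\tau)$ for $u$ has $y_r\ge B$ or $a_r>b$.

Indeed, otherwise $r$ is live at time $b$ and $\hat p_u(b,y_r)\le q_u$. So $u$ marks $r$ at time $b$, contrary to Lemma 4(a).

The witness $(r,\tau)$ for $v$ has $a_r\le\theta$. Otherwise Lemma 4(c) would have ended the epoch by time $\tau$. The observation with $b=\theta$ gives $y_r\ge x$, and so $p_v(\tau,x)\le1/16$. Since no run starts at $\tau$, one is already active. As the gap is quiet, this run has the same state throughout the gap, and
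$$P_s(\mathrm{Bad})\le1/4\qquad\text{for all }s\in(t,t']. \tag{4}$$

Call $u_j$ *far* if its witness has $y_r\ge B_j$. By (3) and the observation, $u_1=v$ is far. The node $u_m$ is not far, since otherwise Lemma 4(b) would make Extend or Climb applicable at its witness time. So for some $j<m$, the node $u_j$ is far and $u_{j+1}$ is not.

Let $(r,\tau)$ be the witness for $u_j$. Since $\tau<x\le B_j\le y_r$, Lemma 4(c) gives
$$P_\tau(U_j)\le1/16.$$

Let $(r',\tau')$ be the witness for $u_{j+1}$. By (3) and the observation, $a_{r'}>e_{j+1}$. Since $\tau'<x$, Lemma 4(c) gives $P_{\tau'}(V_{j+1})\ge7/8$. By (2) and (4),
$$P_{\tau'}(U_j)\ge5/8.$$

Thus $P_s(U_j)$ takes a value below $1/4$ and a value above $1/2$ within the gap. Assign the gap to this run and this index $j$. Any two gaps with the same assignment yield an upcrossing, from the low value in the first to the high value in the second. Pairing such gaps in order shows that there are at most $2Z_j+1$ of them.

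The number of purchases is at most one more than the number of gaps, so it is at most $N$. ∎

### 3.4 Summing the costs

Call a ticket $r$ *doubtful* if $P_t(\text{the optimum misses }r)\ge1/32$ at some time $t\ge a_r$. By closeness, every dropped ticket is doubtful. A ticket with infinite penalty is never doubtful, because no optimum misses it.

A ticket's penalty is known on arrival. Apply Doob's maximal inequality to each ticket, conditioned on the history at its arrival. The expected total penalty of doubtful tickets is then at most $32$ times the expected penalty paid by the optimum.

Define
$$\Psi_\pi=\sum_v w_v\sum_{\text{epochs of }v}N\ +\sum_{r\text{ doubtful}}c_r .$$
This bounds the cost of $A(\hat\pi)$ on every input, for every $\hat\pi$ close to $\pi$. By Lemmas 5 and 6, the first term has expectation at most $C\sum_v w_v\mathbb E[n_v]$, which is $C$ times the optimum's expected service cost. Since $C\ge32$, Proposition 3 follows. ∎

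## 4. Choosing the prior: proof of Proposition 2

We use Sperner's lemma in the following form. Triangulate the simplex $\Delta$ of distributions on $\mathcal I$, and label each vertex $z$ by an input $I$ with $z(I)>0$. Then some cell has a vertex of every label.

Let
$$\lambda=\frac{\min_I\mathrm{OPT}(I)}{2\max_I\mathrm{OPT}(I)},\qquad \pi_z=(1-\lambda)z+\lambda\cdot\text{uniform}\quad(z\in\Delta).$$
Every history has $\pi_z$-probability at least $\lambda/|\mathcal I|$. So the finitely many conditional probabilities are uniformly continuous in $z$. Choose a triangulation so fine that each of them varies by at most $\eta/2$ within a cell.

The inputs with $z(I)=0$ have total $\pi_z$-probability at most $\lambda$. They therefore contribute at most half of $\mathbb E_{\pi_z}[\mathrm{OPT}]$. It follows that some $I$ with $z(I)>0$ satisfies
$$\Psi_{\pi_z}(I)\le2C\cdot\mathrm{OPT}(I).$$
Otherwise we would have $\mathbb E_{\pi_z}[\Psi_{\pi_z}]>C\,\mathbb E_{\pi_z}[\mathrm{OPT}]$, contrary to Proposition 3. Label each vertex $z$ by such an input.

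Take a cell containing every label, and let $z_I$ be its vertex labeled $I$. Put $\hat\pi=\pi_z$ for any one point $z$ of this cell. Then $\hat\pi$ is close to every $\pi_{z_I}$. Hence, for every $I\in\mathcal I$,
$$\operatorname{cost}(A(\hat\pi),I)\le\Psi_{\pi_{z_I}}(I)\le2C\cdot\mathrm{OPT}(I).\qquad ∎$$

Because we used $\eta/2$, every prior sufficiently near $\hat\pi$ also works. For rational weights and penalties, a suitable prior can therefore be found by enumerating rational priors and testing each on all of $\mathcal I$.

## 5. From general delays to a finite family

**Proposition 7.** MLAP on a tree of depth $D$ has a deterministic $(6C+2)$-competitive algorithm.

*Proof.* Let $\rho$ be the weight of the root and $W$ the weight of the whole tree. Here $\mathrm{OPT}$ denotes the optimum of the original instance.

**Batches.** Put $g_0=-\infty$. If some request arrives after $g_{i-1}$, let $\Phi_i(t)$ be the sum of $\omega(t)$ over all requests arriving after $g_{i-1}$, and set
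$$g_i=\max\{t:\Phi_i(t)\le\rho\}.$$
Batch $i$ consists of the requests arriving in $(g_{i-1},g_i]$, and it is nonempty.

The *checkpoint* $g_i$ can be recognized online. Since the input is finite, there are no arrivals in a sufficiently short interval just after any given time. So the known requests determine whether $\Phi_i$ exceeds $\rho$ immediately after the present.

Suppose there are $G$ batches. For each $i$, any schedule either makes a service in $(g_{i-1},g_i]$ or pays more than $\rho$ in delay for batch $i$. Thus
$$G\rho\le\mathrm{OPT}. \tag{5}$$

**Tickets.** Put $\varepsilon=\rho/n$ and $K=\lceil W/\varepsilon\rceil$. For each batch $i$ and each node $v$ with requests in that batch, define
$$\Omega(t)=\sum\big(\omega(t)-\omega(g_i)\big)\qquad(t\ge g_i),$$
where the sum is over those requests. At time $g_i$, issue $K$ tickets at $v$. Ticket $j$ is due at $\max\{t\ge g_i:\Omega(t)\le j\varepsilon\}$. Its penalty is $\varepsilon$ if $j<K$, and $\infty$ if $j=K$.

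Let $s\ge g_i$ be the first time at or after $g_i$ at which a schedule includes $v$. It misses ticket $j$ exactly when $\Omega(s)>j\varepsilon$. So if $\Omega(s)\le K\varepsilon$, the penalty for this group of tickets lies in $[\Omega(s)-\varepsilon,\Omega(s)]$.

Each batch accumulates delay at most $\rho$ up to its checkpoint, and has rounding error at most $n\varepsilon=\rho$. Every schedule therefore satisfies
$$\text{original cost}\le\text{ticket cost}+2G\rho. \tag{6}$$

Conversely, take a schedule for the original instance. Repeat each service at the first checkpoint at or after it, if there is one. For each group of tickets, $\Omega(s)$ is now at most the original delay cost of the corresponding requests. If $\Omega(s)>K\varepsilon\ge W$, add a service of the whole tree at $g_i$ and charge it to that delay. Hence the optimal ticket cost is at most $2\,\mathrm{OPT}$.

**Stages.** Group the batches into stages of $R=\lceil W/\rho\rceil$ consecutive batches; the last stage may be shorter. Treat each stage as a separate ticket input.

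Cut an optimal ticket schedule at the first checkpoint of each stage. Give each stage its own piece. If there is a next stage, also give it a service of the whole tree at that stage's first checkpoint. Every ticket that was served is still served. The added cost is at most $WG/R\le G\rho$. By (5),
$$\sum_{\text{stages}}\text{optimal ticket cost of the stage}\le3\,\mathrm{OPT}. \tag{7}$$

**Finitely many times.** A stage has at most $L=RnK$ tickets, and so at most $2L$ distinct arrival and due times. Label these times as they become known. Give each new time the midpoint of the labels of its two neighbors, using $0$ and $T=2^{2L}$ as outer labels. The labels are integers and preserve order. Relabeling does not change the optimal ticket cost, since services can always be postponed to due times.

Each relabeled stage belongs to one finite family that depends only on the weighted tree. This family consists of all inputs with at most $L$ tickets, times in $\{1,\dots,T\}$ and penalties in $\{\varepsilon,\infty\}$.

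Run a separate copy of the algorithm of Proposition 2 for each stage, and perform the services of all copies. A copy serves only at due times of tickets it has seen, so it can be executed online in real time. By (5), (6) and (7), the total cost is at most $(6C+2)\,\mathrm{OPT}$. ∎

**Bounded delays.** In the model of [5], delays may stay bounded, and an end time is announced when it arrives. All waiting requests must then be served. To handle this model, reparametrize time as $[0,1)$, extend each delay function to time $1$ by its limit, and give every request the additional deadline $1$. The optimum of this instance is at most the original optimum. Run our algorithm until the announced end, and then serve all waiting requests. This last service costs at most $\mathrm{OPT}$.

## 6. From depth to caterpillar dimension

*Proof of Theorem 1.* Fix a partition of $\mathcal T$ into downward paths such that every root–leaf path meets at most $H$ parts. For a node $v$ in a part $P$, let $\ell(v)$ be the weight of the prefix of $P$ ending at $v$. Define
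$$\varphi(v)=\big(P,\lceil\log_2\ell(v)\rceil\big).$$

Build a forest on the image of $\varphi$. The node $(P,i)$ has weight $2^i$. If $P$ contains the root of $\mathcal T$, then $(P,i)$ is a root. Otherwise its parent is $\varphi(u)$, where $u$ is the parent of the top node of $P$. This forest has depth at most $H$. Move every request from $v$ to $\varphi(v)$.

If $X$ is a service in $\mathcal T$, then $\varphi(X)$ is closed under taking parents. For each part $P$, the nodes of $\varphi(X\cap P)$ have distinct power-of-two weights, each at most $2w(X\cap P)$. So $\varphi(X)$ has weight at most $4w(X)$. The optimum in the forest is therefore at most $4\,\mathrm{OPT}$.

Conversely, take a service in the forest. Replace each of its nodes $(P,i)$ by the prefix $\{v\in P:\ell(v)\le2^i\}$. The union is a subtree of $\mathcal T$ containing the root. It has no greater weight, and it serves all the corresponding requests.

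Apply Proposition 7 to each tree of the forest and translate the services back. The resulting algorithm is deterministic and has competitive ratio $O(\log(1+H))$. ∎

## References

1. S. Ahmadian, S. Chawla, R. Kumar, M. Purohit, S. Zhang. Multi-level aggregation via dual fitting: an $O(D)$-competitive algorithm. arXiv:2608.04258, 2026.
2. S. Albers, J. Quedenfeld. Algorithms for right-sizing heterogeneous data centers. SPAA 2021; arXiv, July 2021.
3. Y. Azar, N. Touitou. General framework for metric optimization problems with delay or with deadlines. FOCS 2019.
4. Y. Azar, N. Touitou. Beyond tree embeddings: a deterministic framework for network design with deadlines or delay. FOCS 2020.
5. M. Bienkowski, M. Böhm, J. Byrka, M. Chrobak, C. Dürr, L. Folwarczný, Ł. Jeż, J. Sgall, N. K. Thang, P. Veselý. Online algorithms for multi-level aggregation. ESA 2016; arXiv:1507.02378.
6. N. Buchbinder, M. Feldman, J. Naor, O. Talmon. $O(\text{depth})$-competitive algorithm for online multi-level aggregation. SODA 2017.
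7. P. M. Fenwick. A new data structure for cumulative frequency tables. *Software: Practice and Experience* 24, 1994.
8. P. Gács. Uniform test of algorithmic randomness over a general space. *Theoretical Computer Science* 341, 2005; arXiv:cs/0312039.
9. T. Kesselheim, M. Molinaro, K. Patton, S. Singla. Online algorithms via minimax and posterior matching. arXiv:2608.01616, 2026.
10. Y.-S. Lin, A. Turoczy. Improved and parameterized algorithms for online multi-level aggregation. SWAT 2026; arXiv:2511.23211.
11. J. McMahan. A $D$-competitive algorithm for the multilevel aggregation problem with deadlines. arXiv:2108.04422, 2021.
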